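# The Glauber dynamics of the F model slows down exactly at the phase transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Glauber dynamics for the six-vertex model with weights $a=b=1$, $c\ge1$ (the F model) and zero boundary conditions. For $1\le c\le2$, including the critical point, the mixing time is polynomial on every simply connected domain. For every $c>2$ it is exponential, also under free boundary conditions. The upper bound uses only monotonicity and equilibrium crossing estimates.

## 1. Introduction

### 1.1 The result

Identify the faces of the square lattice with the sites of $\mathbb Z^2$. Sites at Euclidean distance 1 are *neighbours*. A pair at distance $\sqrt2$ is a *diagonal*, called even or odd according to the parity of its endpoints. Two sites are *∗-adjacent* in either case. All other distances are in $\ell^\infty$, and $\Lambda_r(y)$ is the ball of radius $r$ about $y$. We write $\partial V$ for the set of sites outside $V$ with a neighbour in $V$.

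Let $o(x)\in\{0,1\}$ be the parity of $x_1+x_2$. A *height function* satisfies $h\equiv o \pmod 2$ and changes by $\pm1$ between neighbours. Its gradient is a six-vertex configuration. Every unit square has a diagonal with equal heights, and the vertices of weight $c$ are the squares with two such diagonals.

A *domain* is a finite set $V$ such that $\partial V$ consists of even sites. It is *simply connected* if its complement is ∗-connected. One example is a square box with its even boundary sites removed. Let $\Omega_V$ be the set of height functions equal to $o$ off $V$, so that $h=0$ on $\partial V$. The F model with zero boundary conditions is
$$\mu_V(h)\propto c^{\,\#\{\text{diagonals in }V\cup\partial V\text{ with equal heights}\}},\qquad h\in\Omega_V .$$

If all neighbours of $x$ have the same height, let $h^x$ be $h$ with $h(x)$ changed to its other possible value. This reverses the arrows around the face $x$. Otherwise put $h^x=h$. In the *Glauber dynamics*, each $x\in V$ is updated at rate 1, choosing between $h$ and $h^x$ in proportion to their weights. With *free* boundary conditions, the states are all height functions on $\Lambda_n$ modulo constants, and all sites are updated, as in [Liu].

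**Theorem 1.**

**(a)** For $1\le c\le2$ there is $C=C(c)$ such that $t_{\rm mix}\le n^C$ for all $n\ge2$ and every simply connected domain of diameter at most $n$.

**(b)** For $c>2$ there is $\alpha=\alpha(c)>0$ such that, for large $n$, $t_{\rm mix}\ge e^{\alpha n}$ on every simply connected domain containing $\Lambda_n$. The same bound holds on $\Lambda_n$ with free boundary conditions.

The value $c=2$ is the boundary between the disordered and antiferroelectric phases. Part (a) is the main contribution.

### 1.2 Previous work

*Slow mixing.* Liu [Liu] proved exponentially slow mixing with free boundary conditions for $c\ge2.639\max(a,b)$. Fahrbach and Randall [FR] proved it for $c^2>ac+bc+3ab$, which is $c>3$ for the F model. Part (b) reaches the conjectured threshold.

*Fast mixing.* Glauber dynamics is conjectured to mix rapidly throughout the disordered phase [FR]. This was known at the uniform point $c=1$ [LRS, RT, GMP], and for the domino tilings associated with $c=\sqrt2$ [LRS]. Those proofs depend on exact cancellations in the drift of the height function.

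Other algorithms cover more parameters. The directed-loop chain mixes rapidly for $c\le\sqrt2$ [CLL], and Chen and Liu [CL] recently gave an FPRAS in the whole disordered phase. Neither result bounds the mixing time of the face-flip dynamics.

*Methods.* Our recursion is in the tradition of Lubetzky and Sly [LS], who used crossing estimates to lose only a constant factor per scale for the critical Ising model. Their argument needs estimates up to arbitrary boundaries. For the 4-state Potts model, which corresponds to $c=2$, the lack of such estimates led to a quasi-polynomial bound [GLu]. For height functions the known estimates also exclude sloped boundary values.

Ganguly and Gheissari [GG] recently proved polynomial mixing for the one-dimensional interface of the planar Ising model without an exact drift identity. They too combine a multiscale argument with monotonicity to upgrade a weak Poincaré inequality.

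*Scope.* We do not treat $a\ne b$ or $c<1$. Part (a) does not cover free, sloped or other boundary conditions, and its exponent is not explicit.

### 1.3 Idea of the proof

A flat cut splits a domain into smaller domains with zero boundary conditions. The difficulty is to create such a cut at constant cost. We build it by resampling a bounded number of small boxes. To resample a small box we first surround it by a flat circuit, which is built in the same way at a smaller scale. So we never need to equilibrate next to a rough boundary.

This works when heights beyond $\pm K$ occur only in small clusters. Large clusters are removed by resampling nested flat domains, which need not be smaller. We pay for these steps with a weight that counts nested oscillations of size $K$. The weight has polynomial moments under every law that can be coupled within sup-distance 2 of equilibrium. Monotonicity then brings any initial state to equilibrium one layer at a time.

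### 1.4 Inputs

A *circuit* is a simple cycle of neighbouring sites. We use two published equilibrium results.

**Input A** ([DKMO, Theorem 1.4], special case). Let $1\le c\le2$ and $k\ge1$. There is $p>0$ such that the following holds for all large $r$. Fix admissible heights in $\{-1,0,1\}$ outside $\Lambda_{3r}(y)$ and sample the F model inside. With probability at least $p$, some circuit in $\Lambda_{3r}(y)$ surrounding $\Lambda_r(y)$ has $h\ge k$.

**Input B** ([ADG, Proposition 1.1]). Let $0<J<U$ and $\sinh2J=e^{-2U}$. Consider spins $s,s'\in\{\pm1\}$ on the grid $[-n,n]^2$, both $+1$ on the boundary, with weight
$$\exp\sum_{x\sim y}\big(Js_xs_y+Js'_xs'_y+Us_xs'_xs_ys'_y\big).$$
Then $\langle s_0\rangle\le e^{-\beta n}$ for some $\beta=\beta(J,U)>0$.

We also use the FKG and Griffiths inequalities, the Edwards–Sokal coupling, and the monotonicity of FK-Ising measures (see [Gr]). Finally, we use two planar facts [Ke, Chapter 2]. A ∗-path cannot cross a circuit without meeting it. Every finite ∗-connected set is surrounded by a circuit of sites outside it and ∗-adjacent to it.

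## 2. Clusters and monotonicity

Let $c\ge1$. A *system* consists of a finite set $U$, a height function $\xi$, and a set of *active* diagonals. The active diagonals are all those meeting $U$, except possibly some odd diagonals with one endpoint outside $U$.

A configuration is a height function $h$ equal to $\xi$ off $U$, together with a set $\eta$ of *bonds*: active diagonals joining equal heights. Its weight is $(c-1)^{|\eta|}$. Given $h$, each active diagonal with equal heights is a bond according to an independent coin of bias $1-1/c$. The *configuration on $A$* means the heights in $A$ and the bonds meeting $A$. The *configuration off $A$* is the rest.

For a domain $V$, let $\mathbf P_V$ be the system with $\xi=o$ in which all odd diagonals leaving $V$ are inactive. Its height marginal is $\mu_V$. The odd sites outside $V$ play no role, and apart from them $\mathbf P_V$ is symmetric under $h\mapsto-h$.

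For even $k$, a *$k$-cluster* is a component of $\{h\neq k\}$, where connections are made by neighbours and bonds. It is *upper* if $h>k$ on it and *lower* if $h<k$. The height on its boundary is $k$.

Given a set $B$, let $X$ be the union of the $k$-clusters not contained in $U\cap B$, and put
$$W_B^k=(U\cap B)\setminus(X\cup\partial X).$$
Let $\mathcal F_B^k$ be the σ-algebra generated by $W_B^k$ and the configuration off it.

**Lemma 2.1.** The set $W=W_B^k$ is a domain. Given $\mathcal F_B^k$, the configuration on $W$ has law $\mathbf P_W$ with heights shifted by $k$.

*Proof.* Every site outside $W$ lies in $X$ or has height $k$. Since $W$ avoids $\partial X$, we have $h=k$ on $\partial W$. The odd diagonals leaving $W$ end in $X$, so they are not bonds. All other diagonals meeting $W$ are active and lie in $W\cup\partial W$. Conversely, any change on $W$ that keeps those odd diagonals unbonded leaves $X$ unchanged. ∎

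Let $\zeta$ be the set of odd diagonals that are bonds or whose endpoints have a common neighbour of nonzero height. The 0-clusters are determined by $(|h|,\zeta)$ and increase with it. Call an event *calm* if it is a decreasing function of $(|h|,\zeta)$.

The next lemma is a version of known inequalities [DKMO, LO].

**Lemma 2.2.**

(a) Events decreasing in $h$ and the coins are positively correlated, and their probabilities decrease with $\xi$. Upper $k$-clusters increase with $h$ and the coins.

(b) If $\xi\ge0$, calm events are positively correlated. Given $(|h|,\zeta)$, the 0-clusters contained in $U$ have independent fair signs, and the others are upper.

*Proof.* (a) Height functions form a distributive lattice. The weight $\prod c^{-|h(x)-h(y)|/2}$ over active diagonals satisfies the FKG lattice condition, and the coins are independent of $h$. If the ends of a diagonal have different heights, both above $k$, they are joined above $k$ through a common neighbour. So upper clusters may be defined using coins in place of bonds.

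(b) Put $H=|h|$, and record the signs of $h$ at odd sites. Given $H$, these signs form a ferromagnetic Ising model on the active odd diagonals, with some signs fixed to $+$ by $\xi$. They are constrained to be constant around each even site where $H>0$.

By Griffiths' second inequality, the partition function of this Ising model is log-supermodular in the set of constraints. Hence $H$ satisfies the lattice condition. Given $H$, the set $\zeta$ is the corresponding FK-Ising configuration with the constrained edges forced open. It is positively associated and increases with $H$. Therefore $(H,\zeta)$ is positively associated. The last claim is the Edwards–Sokal coupling. ∎

For a domain $W\subset U$, let $D_W$ be the event that $h=0$ on $\partial W$ and no odd diagonal leaving $W$ is a bond. This event is calm, since the common neighbours of the ends of such a diagonal lie in $\partial W$. Given $D_W$, the configuration on $W$ has law $\mathbf P_W$ and is independent of the rest.

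## 3. Spins, and the proof of Theorem 1(b)

The following representation is known; see [GP, GLa, ADG]. Let $V$ be simply connected. Put $\sigma=(-1)^{h/2}$ on even sites and $\tau=(-1)^{(h-1)/2}$ on odd sites. This identifies $\Omega_V$ with the spin configurations that are $+$ off $V$ and have a diagonal with equal spins in every unit square.

Let $G^*$ be the plane graph of odd sites of $V$ and their diagonals. Let $E$ be the set of even diagonals crossing its edges. Call $e\in E$ *open* if its endpoints have equal heights and the crossing diagonal is not a bond. Let $\omega$ be the set of open edges.

After summing out the other bonds, an edge of $E$ has relative weight $c-1$ if it is closed with equal $\sigma$, and weight 1 otherwise. The only constraint on $\tau$ is that it agrees across closed edges. By Euler's formula, summing over $\tau$ gives a factor proportional to $2^{|\omega|+k(\omega)}$, where $k(\omega)$ counts components in the plane dual of $G^*$.

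Give these components independent fair signs $s$. Then $(\sigma,s)$ has weight
$$\prod_{xy\in E:\ \sigma_x=\sigma_y}(c+s_xs_y),\tag{3.1}$$
subject to $\sigma=+$ off $V$ and to $s$ being constant on each face of $G^*$. The same computation applies to the free box, with no constraint on $\sigma$.

**Proof of Theorem 1(b).** We use a fault-line argument [Ra, Liu], with Input B replacing the Peierls bound. Define
$$e^{4J}=\frac{c+1}{c-1},\qquad e^{4U}=c^2-1,\qquad s'=s\sigma .$$
Then (3.1) is the weight in Input B, and $\sinh2J=e^{-2U}$. Moreover $J<U$ exactly when $c>2$.

Call $e\in E$ a *wall* if $\tau$ differs across it. Walls are open, so the probability that walls connect $u$ to $v$ is at most $\mathbf E[s_us_v]$.

Suppose $u\in\Lambda_{n/2}$ and $|u-v|\ge n/10$. All interactions and constraints are ferromagnetic in $(s,\sigma)$. By Griffiths' inequality, setting both spins to $+$ on $\{x:|x-u|_1\ge2\lfloor n/40\rfloor\}$ increases $\mathbf E[s_us_v]$. Input B then bounds it by $e^{-\beta\lfloor n/40\rfloor}$. Hence the event $\mathrm{Long}$, that walls connect some such pair in $\Lambda_{n/2}$, has exponentially small probability.

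The odd sites with $|x|_1<2\lfloor n/4\rfloor$ form a rotated square grid. A *cross* is a pair of paths in this grid joining the two pairs of opposite sides. Any two crosses meet. Let $T\in\{\pm1\}$ be the sign of a $\tau$-monochromatic cross, and let $T=0$ if there is none.

Outside $\mathrm{Long}$, the walls together with the four even diagonals around any one odd site cannot join opposite sides. By planar duality, there is a monochromatic cross avoiding that site. So outside $\mathrm{Long}$ we have $T\ne0$, and no single flip changes $T$.

By the symmetry $h\mapsto-h$, $\mathbf ET=0$. Thus $\operatorname{Var}T\ge1/2$ for large $n$, while the Dirichlet form of $T$ is $O(n^2\mathbf P(\mathrm{Long}))$. The spectral gap is therefore exponentially small.

In the free box, the spins are determined by the arrows only up to $(\sigma,\tau)\mapsto(-\sigma,-\tau)$. Exchanging the roles of the two sublattices gives an analogous variable $T'$ for $\sigma$. The product $TT'$ is a function of the arrows and is odd under $h\mapsto-h$, so the same argument applies to it. ∎

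## 4. Two crossing estimates

From now on $1\le c\le2$, and constants may depend on $c$.

**Lemma 4.1.** For all $k,\ell\ge1$ there is $p>0$ such that the following holds for large $r$. In any system with $\xi\ge-\ell$ and $U\supset\Lambda_{3r+1}(y)$, with probability at least $p$ some circuit in $\Lambda_{3r}(y)$ surrounding $\Lambda_r(y)$ has $h\ge k$.

*Proof.* After shifting heights and increasing $k$, Lemma 2.2(a) lets us assume $\xi=o$. Conditioning on the calm event $\{|h|\le1\text{ off }\Lambda_{3r}(y)\}$ decreases the probability of such a circuit with $|h|\ge k$. Input A bounds the conditional probability below. Given $(|h|,\zeta)$, the circuit is positive with probability at least $1/2$. ∎

**Lemma 4.2.** There is $p_0\in(0,1)$ such that, for every integer $t\ge0$ and every domain $V$ of diameter at most $2000(t+1)$,
$$\mathbf P_V(\text{all 0-clusters have diameter at most }t)\ge p_0 .$$

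*Proof.* For bounded $t$ this is clear, so let $t$ be large. A *diamond* is a domain $\{|x-z|_1<2m\}$ with $z$ even. Its boundary is a cycle of even diagonals.

Choose a diamond $V'\supset V$ with $m=2010(t+1)$. Both $D_V$ and the event in the lemma are calm, so it suffices to treat $V'$. Let $V''$ be the concentric diamond of twice the radius, and use the representation of Section 3 on $V''$. Let $\omega^\pm$ be the open edges with $\sigma=\pm$.

*The pair $(\omega^+,-\omega^-)$ is positively associated*, as in [GLa]. Indeed, identify $\partial V''$ to one vertex. By (3.1), the weight of $\sigma$ is $Z(\{\sigma=+\})\,Z(\{\sigma=-\})$, where
$$Z(A)=\sum_{s\in\{\pm1\}^A}\ \prod_{xy\subset A}(c+s_xs_y).$$
By Griffiths' inequalities, the Ising sum over all spins is increasing and log-supermodular in the set of edges used. Hence $Z$ is log-supermodular, and $\sigma$ satisfies the lattice condition. Given $\sigma$, the sets $\omega^\pm$ are independent FK-Ising configurations on the two induced subgraphs, and each increases with its subgraph. This proves the claim.

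Put $r=\lfloor t/40\rfloor$. For even $y$ within distance $r$ of $V'$, let $\Delta_y=\{|x-y|_1<8r\}$. Let $O_y$ be the event that a cycle of $\omega^+$ in $\Delta_y$ surrounds the odd sites of $\Lambda_r(y)$.

Condition on the decreasing event that the cycle $\partial\Delta_y$ lies in $\omega^-$. Inside it we see $\mathbf P_{\Delta_y}$ shifted by some $k\equiv2\pmod4$. By Lemma 4.1, with probability bounded below there is a circuit with $h\ge k+3$ around $\Lambda_r(y)$. A path of odd diagonals can pass from height $k+1$ to $k+3$ only across an open edge of height $k+2$. By planar duality, $O_y$ then occurs. So $\mathbf P(O_y)$ is bounded below.

Take a bounded number of points $y$ forming a grid of mesh at most $r/2$ that covers $V'\cup\partial V'$. Condition on the increasing event that the cycle $\partial V'$ lies in $\omega^+$. This produces a shift of $\mathbf P_{V'}$ inside. By association, all the $O_y$ occur with conditional probability bounded below.

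Keep the outermost of the resulting cycles. Two of them with overlapping interiors must intersect. So they form a connected set meeting $\partial V'$, and all have the height of $\partial V'$. After undoing the shift, every 0-cluster in $V'$ is trapped inside one of them and has diameter at most $16r\le t$. ∎

## 5. A weighted Poincaré inequality

Set
$$C_0=\frac6{p_0}+\frac{24}{p_0^2},\qquad L=2C_0 .$$
Then fix an even $K\ge20$ so large that
$$\delta:=(1-p_0)^{K/2-7}\le\frac1{8L^2}.\tag{5.1}$$
Constants denoted $C$ may depend on $K$. It is essential that $C_0$ does not. Throughout this section $V$ is any domain and $\mathbf P=\mathbf P_V$.

### 5.1 Statement

A *$d$-chain of length $m$ around $x$* is a sequence of disjoint circuits $\gamma_1,\dots,\gamma_m$ in $V$, each surrounding the next and all surrounding $x$, for which there are integers $k_i$ with
$$k_0=0,\qquad |k_i-k_{i-1}|=K,\qquad |h-k_i|\le d\ \text{ on }\gamma_i .$$
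Let $N_x^A(h)$ be the maximal length of a 1-chain around $x$ whose sites all lie within distance 1 of $A$. For $g:\Omega_V\to\mathbb R$, put $\nabla_xg(h)=g(h^x)-g(h)$ and
$$\mathcal D_A(g)=\sum_{x\in V\cap A}\mathbf E\big[L^{N_x^A}\,|\nabla_xg|^2\big].$$
This increases with $A$. Write $N_x=N_x^V$ and $\mathcal D=\mathcal D_V$.

The *size* of a set is the width plus the height of its bounding rectangle. Let $\kappa(r)$ be the least constant such that $\operatorname{Var}g\le\kappa(r)\mathcal D(g)$ for all $g$ and all domains of size at most $r$. It is finite, because height functions that agree off a finite set are connected by flips in that set.

**Proposition 5.1.** $\kappa(r)\le r^C$ for $r\ge2$.

The purpose of the weight is the factor $L^{-1}$ in the following bound. For $k\in\{0,K,-K\}$,
$$\mathbf E\operatorname{Var}(g\mid\mathcal F_B^k)\le L^{-\mathbf 1[k\ne0]}\,\kappa(\operatorname{size}(V\cap B))\,\mathcal D_B(g).\tag{5.2}$$

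To see this, apply Lemma 2.1 and the definition of $\kappa$ in $W=W_B^k$. If $k=0$, a chain in $W$ is a chain in $V$.

If $k=\pm K$, take a chain for $h-k$ in $W$. Consider the ∗-component of $W$ containing its outermost circuit, or containing $x$ if the chain is empty. This component is surrounded by a circuit of ∗-adjacent sites outside $W$. Each of these sites lies in $\partial W$ or has a neighbour there. So it satisfies $|h-k|\le1$, and in particular lies in $V$. Adding this circuit gives a chain for $h$ that is longer by one.

### 5.2 Extreme clusters and barriers

Call upper $K$-clusters and lower $(-K)$-clusters *extreme*. For a set $B$, let $X_B$ be the union of the extreme clusters not contained in $B$, and put
$$U_B=(V\cap B)\setminus(X_B\cup\partial X_B).$$
Let $\mathcal G_B$ be generated by $U_B$ and the configuration off $U_B$.

As in Lemma 2.1, given $\mathcal G_B$ the configuration on $U_B$ is a system, with the diagonals from $U_B$ to $X_B$ made inactive. These diagonals are odd, since the common neighbours of their endpoints lie in $\partial X_B$. All fixed heights ∗-adjacent to $U_B$ lie in $[-K-1,K+1]$.

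Every extreme cluster lies in a single $K$-cluster and in a single $(-K)$-cluster. Hence
$$\mathcal G_R\subset\mathcal G_B\subset\mathcal F_B^{\pm K}\qquad\text{for }B\subset R.$$

Fix a large integer $t$, and call a cluster *small* if its diameter is at most $t$. Define two families of events:

- $S_y^+$ (resp. $S_y^-$): no upper (resp. lower) 0-cluster meets both $\Lambda_t(y)$ and the complement of $\Lambda_{2t}(y)$. This depends only on the heights and bonds within $\Lambda_{2t+1}(y)$.
- $T_B^+$ (resp. $T_B^-$): all upper (resp. lower) extreme clusters contained in $B$ are small.

**Lemma 5.2.** Let $B=\Lambda_{5t}(y)$. On the event $X_B\cap\Lambda_{4t}(y)=\emptyset$, we have $\mathbf P(S_y^\pm\mid\mathcal G_B)\ge p_1$, where $p_1>0$ depends only on $c$ and $K$.

*Proof.* By symmetry, consider $S_y^+$. The set $U=U_B$ contains $V\cap\Lambda_{4t-1}(y)$. Replace the boundary function $\xi$ by $\xi'=\min(|\xi|,K+o)$. This only raises the heights ∗-adjacent to $U$, so it decreases the probability of $S_y^+$. It now suffices to bound below the probability of the calm event $S=S_y^+\cap S_y^-$.

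Let $\tilde U=U\cup(\Lambda_{7t}(y)\setminus V)$. Consider the system on $\tilde U$ with boundary function $\xi'$, in which only the diagonals from $U$ to $X_B$ are inactive. We recover the previous system by conditioning on a calm event: $h=0$ at the even sites outside $V$, and no odd bond has an endpoint outside $V$. By Lemma 2.2(b), we may therefore work in $\tilde U$.

Apply Lemma 4.1 to $-h$. With probability bounded below, a circuit in $\Lambda_{3t}(y)$ with $h\le-1$ surrounds $\Lambda_t(y)$. The 0-clusters not contained in $\tilde U$ are upper, so they then avoid $\Lambda_t(y)$.

The event that they avoid $\Lambda_t(y)$ belongs to $\mathcal F^0_{\tilde U}$. Given this σ-algebra, all other 0-clusters are small with probability at least $p_0$, by Lemmas 2.1 and 4.2. Then $S$ occurs. ∎

**Lemma 5.3.** Let $\operatorname{diam}B\le2000t$. Let $A$ be the intersection of an event in $\mathcal G_B$ with any collection of the events $T_B^+$ and $S_y^+$. Then
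$$\mathbf P(A\cap T_B^-\mid\mathcal F_B^{-K})\ge p_0\,\mathbf P(A\mid\mathcal F_B^{-K}).$$
The same holds with all signs reversed.

*Proof.* Fix an atom of $\mathcal F_B^{-K}$ that meets $A$. With conditional probability at least $p_0$, all $(-K)$-clusters in $W_B^{-K}$ are small. This implies $T_B^-$.

Every upper 0-cluster or upper $K$-cluster lies in a single $(-K)$-cluster. So it is either fixed on the atom or small. Neither kind can violate $A$. ∎

### 5.3 Building barriers by local resampling

Let $Q_s(y)$ be the event that no extreme cluster meets both $\Lambda_{2s}(y)$ and $\Lambda_{3s}(y)^c$, or both $\Lambda_{8s}(y)$ and $\Lambda_{9s}(y)^c$. Let $\Pi_Bg$ be the conditional expectation of $g$ given the heights off $B$.

Let $\lambda(s)$ be the least constant such that, for all $V$, $y$ and $g$,
$$\mathbf E\big[\mathbf 1_{Q_s(y)}(g-\Pi_{\Lambda_s(y)}g)^2\big]\le\lambda(s)\,\mathcal D_{\Lambda_{9s}(y)}(g).$$
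It is finite for the same reason as $\kappa$.

We need one elementary inequality. If $\mathbf P(A'\mid\mathcal H)\ge p\,\mathbf P(A\mid\mathcal H)$ with $p\le1$, and $\bar A=\{\mathbf P(A\mid\mathcal H)>0\}$, then
$$\mathbf E[\mathbf 1_Af^2]\le\frac4p\,\mathbf E[\mathbf 1_{A'}f^2]+\frac6p\,\mathbf E[\mathbf 1_{\bar A}\operatorname{Var}(f\mid\mathcal H)].\tag{5.3}$$
Indeed, $m=\mathbf E[f\mid\mathcal H]$ satisfies $\mathbf E[\mathbf 1_Am^2]\le p^{-1}\mathbf E[\mathbf 1_{A'\cap\bar A}m^2]$. Now use $(u+v)^2\le2u^2+2v^2$ to pass from $f$ to $m$ and back.

**Lemma 5.4.** Let $t$ be large and $\operatorname{diam}R\le2000t$. Let $Y^+$ and $Y^-$ be sets of at most $10^4$ points each, at distance more than $10t$ from each other. Let $Q\in\mathcal G_R$. Suppose that for every $y\in Y^+\cup Y^-$ the box $\Lambda_{50t}(y)$ lies in $R$ and, on $Q$, avoids $X_R$. Put
$$G=\bigcap_{y\in Y^+}S_y^+\cap\bigcap_{y\in Y^-}S_y^- .$$
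Then for every $f:\Omega_V\to\mathbb R$,
$$\mathbf E[\mathbf 1_Qf^2]\le C\,\mathbf E[\mathbf 1_Gf^2]+\Big(\tfrac12\kappa(\operatorname{size}(V\cap R))+C\lambda(5t)\Big)\mathcal D_R(f).$$

*Proof.* **Step 1: make the extreme clusters small.** By Lemma 5.3 and (5.3), we can pass from $Q$ to $Q\cap T_R^+$ using $\mathcal F_R^K$. We can then pass to $A_0=Q\cap T_R^+\cap T_R^-$ using $\mathcal F_R^{-K}$. By (5.2),
$$\mathbf E[\mathbf 1_Qf^2]\le\frac{16}{p_0^2}\,\mathbf E[\mathbf 1_{A_0}f^2]+\frac{C_0}{L}\,\kappa(\operatorname{size}(V\cap R))\,\mathcal D_R(f),$$
and $C_0/L=1/2$.

**Step 2: add the barriers.** List the points of $Y^+$ and then those of $Y^-$. Let $A_j$ be the intersection of $A_0$ with the first $j$ events in $G$. Let $y$ be the $j$th point and $B=\Lambda_{5t}(y)$. We claim that
$$\mathbf P(A_j\mid\mathcal G_B)\ge p_1p_0^2\,\mathbf P(A_{j-1}\mid\mathcal G_B).\tag{5.4}$$

Fix an atom of $\mathcal G_B$ meeting $A_{j-1}$, and let $\nu$ be the conditional law. Throughout this atom $Q$ holds, and every extreme cluster contained in $R$ but not in $B$ is small. Since $X_R$ avoids $\Lambda_{50t}(y)$, it follows that $X_B$ avoids $\Lambda_{4t}(y)$ and that $Q_{5t}(y)$ holds.

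Suppose $y\in Y^+$, and let $S$ be the intersection of the earlier barrier events. The events $S$, $S_y^+$ and $T_B^+$ are decreasing in heights and coins. Lemma 5.2 gives $\nu(S_y^+)\ge p_1$, and Lemma 5.3 gives $\nu(T_B^+)\ge p_0$. By Lemmas 5.3 and 2.2(a),
$$\nu(S\cap S_y^+\cap T_B^+\cap T_B^-)\ge p_0\,\nu(S\cap S_y^+\cap T_B^+)\ge p_1p_0^2\,\nu(S).$$
On the atom, the event on the left implies $A_j$. Also $A_{j-1}\subset S$. This proves (5.4) for $y\in Y^+$. For $y\in Y^-$, the barrier events at $Y^+$ are fixed on the atom, and the argument is symmetric.

Now apply (5.3) with $\mathcal H=\mathcal G_B$. We showed that $\bar A_{j-1}\subset Q_{5t}(y)$. Since $\Pi_Bf$ is $\mathcal G_B$-measurable,
$$\mathbf E[\mathbf 1_{\bar A_{j-1}}\operatorname{Var}(f\mid\mathcal G_B)]\le\mathbf E[\mathbf 1_{Q_{5t}(y)}(f-\Pi_Bf)^2]\le\lambda(5t)\,\mathcal D_R(f).$$
Iterating over the boundedly many $j$ completes the proof. ∎

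### 5.4 The two recursions

**Lemma 5.5.** For large $s$, $\ \lambda(s)\le C\kappa(36s)+C\lambda(5\lfloor s/100\rfloor)$.

*Proof.* All boxes are centred at the same point. Put
$$t=\lfloor s/100\rfloor,\qquad R=\Lambda_{9s}\setminus\Lambda_{2s},\qquad Q=Q_s,\qquad f=g-\Pi_{\Lambda_s}g .$$
Then $Q\in\mathcal G_R$, and on $Q$ we have $X_R\subset\Lambda_{3s}\cup\Lambda_{8s}^c$. Take $Y^+$ and $Y^-$ to be points spaced $t$ apart along the squares of radii $5s$ and $6s$. Lemma 5.4 applies, and it remains to bound $\mathcal D_R(f)$ and $\mathbf E[\mathbf 1_Gf^2]$.

For $x\in R$, the operator $\nabla_x$ commutes with $\Pi_{\Lambda_s}$, and $N_x^R$ does not depend on the heights in $\Lambda_s$. Hence $\mathcal D_R(f)\le\mathcal D_R(g)$.

The event $G$ implies the event $G'$ that no 0-cluster meets both $\Lambda_{4s}$ and $\Lambda_{7s}^c$. Both $G'$ and $\mathbf 1_{G'}\mathbf E[g\mid\mathcal F^0_{\Lambda_{7s}}]$ are determined by the configuration off $\Lambda_s$. The conditional expectation of $g$ given that configuration is $\Pi_{\Lambda_s}g$. Therefore, by (5.2),
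$$\mathbf E[\mathbf 1_{G'}f^2]\le\mathbf E\operatorname{Var}(g\mid\mathcal F^0_{\Lambda_{7s}})\le\kappa(28s)\,\mathcal D_{\Lambda_{9s}}(g).\qquad∎$$

**Lemma 5.6.** $\ \kappa(r)\le C+C\kappa(7r/8)+C\max_{s\le r/200}\lambda(s)$.

*Proof.* Choose coordinates so that $V$ has bounding rectangle $[0,w]\times[0,w']$, with $w\ge w'$ and $w+w'\le r$. Bounded $w$ contributes the constant term, so let $w$ be large. Put
$$B_1=\{x_1\le0.75w\},\qquad B_2=\{x_1\ge0.25w\},\qquad m_i=\mathbf E[g\mid\mathcal F_{B_i}^0].$$
By (5.2),
$$\mathbf E(g-m_i)^2\le\kappa(7r/8)\,\mathcal D(g).\tag{5.5}$$

Let $G_1\in\mathcal F^0_{B_1}$ be the event that no 0-cluster meets both $B_1^c$ and $\{x_1\le0.55w\}$. Let $G_2\in\mathcal F^0_{B_2}$ be the event that none meets both $B_2^c$ and $\{x_1\ge0.45w\}$. By Lemma 4.2, $\mathbf P(G_2)\ge p_0$.

Let $a_i\subset G_i$ be an atom of $\mathcal F^0_{B_i}$, with remaining domain $W_i$, and write $D_i=D_{W_i}$. The atom $a_i$ is the intersection of $D_i$ with a specification of the configuration off $W_i$. Both $a_i$ and $D_i$ are determined by the configuration on $V\setminus W_i$, and this set is contained in $W_{3-i}$. Using conditional independence twice, and then Lemma 2.2(b),
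$$\mathbf P(a_1\cap a_2)=\mathbf P(a_1\mid D_1)\,\mathbf P(a_2\mid D_2)\,\mathbf P(D_1\cap D_2)\ge\mathbf P(a_1)\mathbf P(a_2).$$

Let $m$ be the constant $\mathbf E[m_2\mid G_2]$. By Jensen's inequality,
$$p_0\,\mathbf E[\mathbf 1_{G_1}(m_1-m)^2]\le\sum_{a_1,a_2}\mathbf P(a_1)\mathbf P(a_2)\big(m_1(a_1)-m_2(a_2)\big)^2\le\mathbf E(m_1-m_2)^2 .$$
Together with (5.5), this gives
$$\mathbf E[\mathbf 1_{G_1}(g-m)^2]\le C\kappa(7r/8)\,\mathcal D(g).$$

Apply Lemma 5.4 to $f=g-m$, with $t=\lfloor w/1000\rfloor$ and $Q$ the whole space. Let $R$ be the $50t$-neighbourhood of the rectangle, so that $X_R=\emptyset$. Take $Y^+$ and $Y^-$ to be points of the rectangle spaced $t$ apart on the lines $x_1=\lfloor0.6w\rfloor$ and $x_1=\lfloor0.7w\rfloor$. Then $G\subset G_1$, so
$$\operatorname{Var}g\le\Big(\tfrac12\kappa(r)+C\kappa(7r/8)+C\lambda(5t)\Big)\mathcal D(g).$$
Take the supremum over $V$ and $g$, and absorb the finite term $\tfrac12\kappa(r)$. ∎

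*Proof of Proposition 5.1.* Put $\Phi(r)=1+\kappa(r)+\max_{s\le r/100}\lambda(s)$. Lemmas 5.5 and 5.6 give $\Phi(r)\le C\Phi(7r/8)$. So $\Phi$ grows polynomially. ∎

## 6. Moments of the weights

Let $N_x^*$ be the maximal length of a 5-chain around $x$.

**Lemma 6.1.** If $V$ is simply connected with diameter at most $n$, where $n\ge2$, then $\mathbf E_V[L^{2N_x^*}]\le n^C$.

*Proof.* **One step.** Take any domain $V'$ of diameter $d$. For even $k\ge2$, let $A_k$ be the event that $W_{V'}^k$ has a ∗-component of diameter greater than $d/2$. Let $A'_k$ be the event that some upper $k$-cluster has diameter greater than $d/2$.

We have $A'_k\subset A_k$, and Lemmas 2.1 and 4.2 give $\mathbf P_{V'}(A'_k)\le(1-p_0)\mathbf P_{V'}(A_k)$. Each ∗-component of $W_{V'}^{k+2}$ is surrounded by a circuit with $h\ge k+1$, so $A_{k+2}\subset A'_k$. Hence
$$\mathbf P_{V'}(A_k)\le(1-p_0)^{k/2-1}\le\delta\qquad\text{for }k\ge K-12.\tag{6.1}$$
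The same holds for negative levels.

**Exploration.** Fix one of the $2^m$ possible sequences $k_1,\dots,k_m$. Put $\ell_0=0$ and
$$\ell_i=k_i-6\operatorname{sign}(k_i-k_{i-1}).$$
Then $\ell_i-\ell_{i-1}$ has the sign of $k_i-k_{i-1}$ and absolute value at least $K-12$.

Let $V_0=V$. Given that the configuration on $V_{i-1}$ has law $\mathbf P_{V_{i-1}}$ shifted by $\ell_{i-1}$, apply Lemma 2.1 to it at level $\ell_i$. Let $V_i$ be the ∗-component of $x$ in the remaining domain, or the empty set if there is none.

Suppose there is a 5-chain $\gamma_1,\dots,\gamma_m$ with these levels. We claim that $V_i$ contains $\gamma_i$ and its interior. This set lies in $V_{i-1}$, by induction or, for $i=1$, by simple connectivity.

Say $k_i>k_{i-1}$; the other case is symmetric. The $\ell_i$-clusters reaching outside $V_{i-1}$ are lower, while $h>\ell_i$ on $\gamma_i$. So neither these clusters nor their boundaries meet $\gamma_i$ or its interior. This proves the claim.

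In particular, every $V_i$ has diameter at least 2. Thus $\operatorname{diam}V_i\le\frac12\operatorname{diam}V_{i-1}$ for at most $\log_2n$ indices $i$. By (6.1), at each step the opposite inequality has conditional probability at most $\delta$. A union bound over level sequences and sets of indices gives
$$\mathbf P(N_x^*\ge m)\le4^m\,\delta^{\,m-\log_2n}.$$
By (5.1), $\mathbf E[L^{2N_x^*}]\le2\,\delta^{-\log_2n}$. ∎

## 7. Proof of Theorem 1(a)

Write $\mu=\mu_V$, and let $\mathcal E$ be the Dirichlet form of the dynamics. A flip changes $\mu$ by a factor of at most $c^4$, so
$$\sum_x\mathbf E_\mu|\nabla_xg|^2\le C\,\mathcal E(g,g).$$

Couple all initial states using the same clocks and the same uniform variables for the updates. The update rule is monotone in the surrounding heights, including boundary heights, and it commutes with adding 2 to all heights. So this coupling preserves the relation $\|h-h'\|_\infty\le2$.

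Call a law $\nu$ on $\Omega_V$ *close* if there is a coupling of $h\sim\nu$ and $H\sim\mu$ with $\|h-H\|_\infty\le2$. If $\nu$ is close, so is its evolution $\nu_t$ at every time $t$.

**Close laws mix in polynomial time.** Let $\nu$ be close, with density $f$ with respect to $\mu$. In the coupling, both $h$ and $h^x$ are within sup-distance 4 of $H$. So a 1-chain for either is a 5-chain for $H$. Using $|\nabla_x\sqrt f|^2\le f(h)+f(h^x)$ and Lemma 6.1,
$$\mathbf E_\mu\big[L^{2N_x}|\nabla_x\sqrt f|^2\big]\le\mathbf E_\nu\big[L^{2N_x(h)}+c^4L^{2N_x(h^x)}\big]\le(1+c^4)\,\mathbf E_\mu\big[L^{2N_x^*}\big]\le n^C .$$
Proposition 5.1 and the Cauchy–Schwarz inequality now give
$$\|\nu-\mu\|_{\rm TV}^2\le\operatorname{Var}_\mu\sqrt f\le n^C\,\mathcal D(\sqrt f)\le n^{C'}\mathcal E(\sqrt f,\sqrt f)^{1/2}.\tag{7.1}$$

Let $f_t$ be the density of $\nu_t$. The relative entropy of $\nu_t$ with respect to $\mu$ is initially at most $\log(1/\min\mu)\le Cn^2$. It decreases at rate
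$$\mathcal E(f_t,\log f_t)\ge4\,\mathcal E(\sqrt{f_t},\sqrt{f_t}).$$
Total variation distance to $\mu$ is nonincreasing in time. Squaring (7.1) and integrating over $[0,T]$ therefore yields
$$\|\nu_T-\mu\|_{\rm TV}^4\le n^{C''}/T .$$
Put $M=n+1$ and $\varepsilon=1/(4M)$. There is thus a time $T$, polynomial in $n$, at which every close law is within $\varepsilon$ of $\mu$.

**Arbitrary initial states.** Fix $h\in\Omega_V$ and sample $H\sim\mu$. Define
$$H_j=\max\{H-2j,\ \min(h,\,H+2j)\}\in\Omega_V,\qquad0\le j\le M .$$
Then $H_0=H$ and $\|H_{j+1}-H_j\|_\infty\le2$. All heights are bounded by $n+1$ in absolute value, so $H_M=h$. Run these initial states under the common coupling.

We show by induction that the law of $H_j(jT)$ is within $j\varepsilon$ of $\mu$. This is clear for $j=0$. Suppose it holds for $j$. Since $\|H_{j+1}(jT)-H_j(jT)\|_\infty\le2$, the law of $H_{j+1}(jT)$ is within $j\varepsilon$ of a close law. After a further time $T$, it is within $(j+1)\varepsilon$ of $\mu$.

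Taking $j=M$ gives $t_{\rm mix}\le MT\le n^C$. ∎
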